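\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\rot}{\intercal}
\newcommand{\ce}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Round}{\mathtt{OneRound}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}{Problem}
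\numberwithin{equation}{section}

\title{\textbf{Spectral Sparsification at the Ramanujan Bound\\ in Nearly-Linear Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1+\eps)$-spectral sparsifier of a weighted graph $G$ with $n$ vertices and $m$ edges is a reweighted subgraph $H$ whose Laplacian satisfies $(1-\eps)L_G\preceq L_H\preceq(1+\eps)L_G$. The smallest sparsifiers known for general graphs have $(4+o(1))\,n/\eps^2$ edges, twice as many as a Ramanujan graph needs to approximate the complete graph. The fastest known algorithm that achieves even $O(n/\eps^2)$ edges runs in $\tO(m/\eps^3)$ time.

We remove both the factor of two and the dependence of the runtime on $\eps$. Every graph has a $(1+\eps)$-spectral sparsifier with $(2+O(\eps^{1/6}))\,n/\eps^2$ edges, and one with $(2+O(\eps^{1/6}+1/\log m))\,n/\eps^2$ edges can be found in $\tO(m)$ work and polylogarithmic depth. The constant $2$ is optimal by a lower bound of Srivastava and Trevisan. The construction has three parts: (1) sampling rates that exploit the two endpoints of an edge; (2) a proof that an independent sample at these rates becomes a sparsifier after a small change of the weights; (3) a semi-definite program of polylogarithmic width that finds this change.
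\end{abstract}

\section{Introduction}

The cost of storing a graph, and of running most algorithms on it, grows with its number of edges. It is therefore common to replace a dense graph by a sparse one that behaves in the same way. One of the strongest ways to make this precise is due to Spielman and Teng~\cite{ST11}. Given an undirected weighted graph $G$ with $n$ vertices and $m$ edges, a reweighted subgraph $H$ is a \emph{$(1+\eps)$-spectral sparsifier} of $G$ if their Laplacian matrices satisfy
\[
(1-\eps)\,L_G\preceq L_H\preceq(1+\eps)\,L_G .
\]
A construction is judged by its size and by its runtime, and a gap has remained in each.

For the size, Batson, Spielman and Srivastava~\cite{BSS} proved that $(4+o(1))\,n/\eps^2$ edges always suffice, where $o(1)$ tends to zero with $\eps$. Their sparsifiers are called \emph{twice-Ramanujan}, because a Ramanujan graph approximates the complete graph equally well with $(2+o(1))\,n/\eps^2$ edges. Srivastava and Trevisan~\cite{SrTr} showed that some graphs need $(2-o(1))\,n/\eps^2$ edges, and asked which constant is the right one. For the runtime, Lee and Sun~\cite{LS17} obtained $O(n/\eps^2)$ edges in $\tO(m/\eps^{O(1)})$ time.\footnote{The notation $\tO(\cdot)$ hides a fixed power of $\log m$ and nothing that depends on $\eps$. We count arithmetic operations on real numbers. ``With high probability'' means with probability at least $1-m^{-c}$ for any fixed $c$.} The exponent of $1/\eps$ has since been lowered to $3.5$ by Jambulapati, Reis and Tian~\cite{JRT}, and to $3$ by Vaughn~\cite{Vau}.

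We close both gaps with one algorithm.

\begin{thm}\label{thm:graph}
Let $G$ be an undirected weighted graph with $n$ vertices and $m$ edges, let $0<\eps<1$, and let $\eps^{1/6}\leq\eta\leq1$. There is a randomised algorithm with $\tO(m/\eta^{O(1)})$ work and $\tO(1/\eta^{O(1)})$ depth that, with high probability, outputs a $(1+\eps)$-spectral sparsifier of $G$ with at most
\[
(2+O(\eta))\cdot n/\eps^2
\]
edges. All hidden constants are absolute.
\end{thm}

Taking $\eta=\eps^{1/6}$ shows that every graph has a sparsifier with $(2+O(\eps^{1/6}))\,n/\eps^2$ edges. Taking $\eta=\max\{\eps^{1/6},1/\log m\}$ gives $\tO(m)$ work and $\tO(1)$ depth for \emph{every} $\eps$, with $(2+O(\eps^{1/6}+1/\log m))\,n/\eps^2$ edges. So the leading constant of the size is optimal, and the work is optimal up to logarithmic factors. For sums of arbitrary positive semi-definite (\textsf{PSD}) matrices, the same algorithm attains the constant of~\cite{BSS}.

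\begin{thm}\label{thm:matrix}
Let $M_1,\dots,M_m\in\R^{n\times n}$ be non-zero \textsf{PSD} matrices with sum $M$ and with $Z$ non-zero entries in total. Let $0<\eps<1$ and $\eps^{1/6}\leq\eta\leq1$. There is a randomised algorithm with $\tO((Z+n^{\omega})/\eta^{O(1)})$ work and $\tO(1/\eta^{O(1)})$ depth that, with high probability, outputs coefficients $s_e\geq0$, at most $(4+O(\eta))\,n/\eps^2$ of them non-zero, such that
\[
(1-\eps)\,M\preceq\sum_{e=1}^m s_eM_e\preceq(1+\eps)\,M .
\]
Here $\omega$ is an exponent of matrix multiplication, and $\tO(\cdot)$ also hides $\log\kappa$ for a given upper bound $\kappa$ on the ratio of the non-zero eigenvalues of $M$.
\end{thm}

\subsection{Related work}

Table~\ref{tab} lists the main earlier constructions. Those of~\cite{BSS,ALO,LS15,LS17} grow the sparsifier between two moving barriers. De Carli Silva, Harvey and Sato~\cite{CHS} extended the barrier method to matrices of any rank.

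\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Reference & Edges & Time\\
\midrule
Spielman and Srivastava~\cite{SS} & $O(n\log n/\eps^2)$ & $\tO(m)$\\
Batson, Spielman and Srivastava~\cite{BSS} & $(4+o(1))\,n/\eps^2$ & $O(mn^3/\eps^2)$\\
Lee and Sun~\cite{LS17} & $O(n/\eps^2)$ & $\tO(m/\eps^{O(1)})$\\
Jambulapati, Reis and Tian~\cite{JRT} & $O(n/\eps^2)$ & $\tO(m/\eps^{3.5})$\\
Vaughn~\cite{Vau} & $O(n/\eps^2)$ & $\tO(m/\eps^{3})$\\
Theorem~\ref{thm:graph} & $(2+o(1))\,n/\eps^2$ & $\tO(m)$\\
\bottomrule
\end{tabular}
\caption{Constructions of $(1+\eps)$-spectral sparsifiers.}\label{tab}
\end{table}

The lower bound of~\cite[Theorem~1.1]{SrTr} says that a weighted graph with $dn/2$ edges and girth at least $2d^{1/8}+1$ has Laplacian eigenvalues with $\lambda_n/\lambda_2\geq1+4/\sqrt d-O(d^{-5/8})-O(1/n)$. Applied to subgraphs of high-girth expanders of large degree, it gives the bound $(2-o(1))\,n/\eps^2$ quoted above. The same paper shows that the constant $4$ is optimal for an online version of the problem, which the algorithm of~\cite{BSS} also solves.

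Our approach is closest to the discrepancy-based constructions. Reis and Rothvoss~\cite{RR} showed that a Gaussian vector lies close to a ball of the operator norm, using a walk that avoids the directions in which a barrier is strongly curved. Lau, Wang and Zhou~\cite{LWZ} gave a deterministic walk, and \cite{JRT} turned the statement into a fast algorithm through convex optimisation. Vaughn~\cite{Vau} follows the estimated signs of a gradient, and his analysis uses an inverse slack matrix that decreases in expectation. We use versions of all these ideas except the derandomisation.

The inequality that determines our constant comes from Lehner's formula~\cite{Leh} in free probability. Bandeira, Boedihardjo and van Handel~\cite{BBvH} proved that the free model predicts the norm of a random matrix whose entries have small covariance, and Bansal, Jiang and Meka~\cite{BJM} enforced this condition by discarding a few directions. Wang, Lau and Zhou~\cite{WLZ} derandomised these bounds, whose error terms contain powers of $\log n$. Kathuria~\cite{Kat} used Lehner's formula as a potential function for the Kadison--Singer problem. Preserving degrees during sparsification goes back to Chu et al.~\cite{Chu}. To our knowledge, the graph rates of Lemma~\ref{lem:graphrates} and the sharp, dimension-free, coordinate-wise repair of Lemma~\ref{lem:repair} are new. Our proofs use no theorem from free probability.

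\subsection{Organisation}

Section~\ref{sec:pre} fixes notation and lists the known results we use. Section~\ref{sec:overview} presents the algorithm, states the main lemmas, and derives the two theorems from them. The lemmas are proved in Section~\ref{sec:details}.

\section{Preliminaries}\label{sec:pre}

\subsection{Matrices}

We write $\|A\|$ and $\|A\|_F$ for the operator and Frobenius norms, $A^\dagger$ for the pseudoinverse, $A\oplus B$ for the block-diagonal sum, and $A\bullet B=\tr(A^\rot B)$. For $R\succeq0$ let $\|y\|_R^2=y^\rot Ry$. If a random vector $g$ is supported on a set $E'$ and $\E[gg^\rot]\preceq I$, then for any fixed vectors $y_e$
\begin{equation}\label{eq:cov}
\E\,\Big\|\sum_{e}g_ey_e\Big\|_R^2\leq\sum_{e\in E'}\|y_e\|_R^2 ,
\end{equation}
because the left side is the inner product of $\E[gg^\rot]$ with the Gram matrix of the $y_e$. We use three standard results.
\begin{itemize}
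\item \emph{Golden--Thompson inequality.} For symmetric $A$ and $B$, $\tr\ce^{A+B}\leq\tr(\ce^A\ce^B)$.
\item \emph{Matrix Chernoff bound}~\cite{Tro}. Let $X_t$ be independent \textsf{PSD} matrices of order at most $m$, with $\|X_t\|\leq1$ and $\sum_t\E X_t\preceq I$. Then $\Prob[\|\sum_tX_t\|\geq a]\leq m\,\ce^{\ce-1-a}$.
\item \emph{Gaussian trace estimation} (the Johnson--Lindenstrauss lemma). For $A\succeq0$ and $0<\alpha<1$, the average of $h^\rot Ah$ over $O(\alpha^{-2}\log m)$ independent standard Gaussian vectors $h$ lies in $(1\pm\alpha)\tr A$ with high probability.
\end{itemize}

\subsection{Graph Laplacian}

Let $G=(V,E,w)$ have positive weights. After merging parallel edges we may assume that $G$ is simple. Let $\one_u$ be the indicator vector of a vertex $u$, and for an edge $e=uv$ put $M_e=w_e(\one_u-\one_v)(\one_u-\one_v)^\rot$. Then $L_G=\sum_eM_e=B^\rot WB$, where $B$ is the signed incidence matrix and $W$ is the diagonal matrix of weights. We use parallel Laplacian solvers in the following form, which is their preconditioner followed by Richardson iteration.

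\begin{thm}[\cite{PS,KLPSS,SZ}]\label{thm:solver}
For $1/m\leq\eta<1$ one can construct, with high probability, a symmetric linear operator $\Upsilon$ with $(1-\eta/2)L_G^\dagger\preceq\Upsilon\preceq L_G^\dagger$. Constructing $\Upsilon$, and applying it to a vector, take $\tO(m)$ work and $\tO(1)$ depth.
\end{thm}

\subsection{Other notations}

A \emph{family} is a collection $\{A_e\}_{e\in E}$ of at most $m$ \textsf{PSD} matrices of order at most $m$ with $\sum_eA_e\preceq I$. We write $\cA(x)=\sum_ex_eA_e$, and $\one$ for the all-ones vector. A \emph{query} to the family either computes $\cA(x)h$ for given $x$ and $h$, or computes all the numbers $h^\rot A_eh$ for a given $h$.

We also use Ville's inequality: a non-negative supermartingale $(\varphi_t)$ satisfies $\Prob[\max_t\varphi_t\geq a]\leq\E[\varphi_0]/a$.

\section{Overview of our algorithm}\label{sec:overview}

Let $\eta_0\leq1/100$ be a sufficiently small absolute constant. From now on we assume
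\[
\eta\leq\eta_0,\qquad\eps\leq\eta^6,\qquad m>n/\eps^2 .
\]
This loses nothing. If $\eta>\eta_0$, replace $\eta$ by $\eta_0$ and $\eps$ by $\min\{\eps,\eta_0^6\}$. The resulting size $O(n/\eps^2)$ is then within the claimed bound. If $m\leq n/\eps^2$, return the input.

Let $M=\sum_eM_e$ in both settings. As usual, we first normalise $M$ to be close to a projection.

\begin{lem}\label{lem:normal}
One can construct a matrix $J$ with at most $m$ columns and $(1-\eta)M^\dagger\preceq JJ^\rot\preceq M^\dagger$. The matrices $A_e=J^\rot M_eJ$ form a family with $\sum_e\tr A_e\leq n$, and $\|\cA(s-\one)\|\leq(1-\eta)\eps$ implies $(1-\eps)M\preceq\sum_es_eM_e\preceq(1+\eps)M$. The construction, a product with $J$, and a query each take $\tO(1)$ depth, with $\tO(m)$ work for graphs and $\tO(Z+n^\omega)$ work for matrices.
\end{lem}

Both theorems therefore reduce to the following problem.

\begin{prob}\label{prob}
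For the family of Lemma~\ref{lem:normal}, find $s\geq0$ with few non-zero entries such that $\|\cA(s-\one)\|\leq(1-\eta)\eps$.
\end{prob}

We start from a sample in which each $e$ is drawn about $q_e/\eps^2$ times, for suitable rates $q_e$. The sample alone is not a sparsifier, since it may even leave some vertices isolated. We show that it is close to one. A small amount of weight on the unsampled indices repairs it, and this extra weight can be sparsified recursively at negligible cost. Three questions arise:
\begin{itemize}
\item How small can $\sum_eq_e$ be?
\item Why does a small repair exist?
\item How can it be found in a number of steps that does not depend on $\eps$?
\end{itemize}
The next three subsections answer them in turn.

\subsection{Admissible sampling rates}

Given rates $q_e>0$, write $\cB(g)=\sum_eg_eA_e/\sqrt{q_e}$. Up to the factor $\eps$, the sampling error has the form $\cB(g)$ with $\E[gg^\rot]\preceq I$. Lehner's formula suggests that such a matrix should have norm about $1$ when some $R_0\succ0$ satisfies $R_0^{-1}+\E[\cB(g)R_0\cB(g)]\preceq I$. The next definition is a robust form of this inequality. It lets $R_0$ drift, as long as a few linear \emph{tests} per index are passed. It also lets us assume that some linear functions $\Gamma g$ of the noise have been damped.

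\begin{defi}\label{def:adm}
Rates $q\in\R^E_{>0}$ are \emph{admissible} for a family $\{A_e\}_{e\in E}$ if there are matrices $R_0\succ0$ and $\Sigma\succeq0$, a matrix $\Gamma$ with columns $\{\Gamma_e\}_{e\in E}$, and for each $e$ a set $\cQ_e$ of at most $1/\eta$ \textsf{PSD} matrices, such that:
\begin{enumerate}
\item $R_0^{-1}+\Sigma\preceq(1+10\eta)I$.
\item For every $e$ we have $\|\Gamma_e\|^2\leq q_e$, $A_e/(2q_e)\in\cQ_e$, and $R_0\bullet Q\leq1$ for all $Q\in\cQ_e$.
\item Let $E'\subseteq E$, and let $R\succ0$ satisfy $R\bullet Q\leq1+\eta$ for all $Q\in\bigcup_{e\in E'}\cQ_e$. Then every random vector $g$ supported on $E'$ with $\E[gg^\rot]\preceq I$ and $\E[\Gamma gg^\rot\Gamma^\rot]\preceq\eta^2I$ satisfies $\E[\cB(g)R\,\cB(g)]\preceq\Sigma$.
\end{enumerate}
\end{defi}

The first two conditions give $\tr A_e\leq(1+10\eta)R_0\bullet A_e\leq3q_e$. The algorithm only needs $q$. The other objects appear only in the analysis. The constants $4$ and $2$ in our theorems come from the next two lemmas.

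\begin{lem}\label{lem:tracerates}
For any family, positive rates with $q_e\geq4\tr A_e$ are admissible.
\end{lem}

\begin{lem}\label{lem:graphrates}
In the graph setting there is an algorithm with $\tO(m)$ work and $\tO(1)$ depth that, with high probability, finds a set $E_0$ containing all but $\lceil\eta^{-10}\rceil n$ of the edges, and admissible rates for $\{A_e\}_{e\in E_0}$ with $\|q\|_1\leq(2+O(\eta))\,n$.
\end{lem}

The gain for graphs has a simple source. When the complete graph is sampled, half of the variance of the Laplacian lies on its diagonal. The diagonal consists of only $n$ linear functions of the weights, and $\Gamma$ damps them. Lemma~\ref{lem:graphrates} shows that the same gain is available in every graph, however irregular or poorly connected it is.

\subsection{Repairing a random sample}

A \emph{sample at accuracy $\rho$} is drawn as follows. Let $p_e=q_e/\rho^2$ and $T=\lceil\sum_ep_e\rceil$. Draw $j_1,\dots,j_T$ independently, each equal to $e$ with probability $p_e/T$ and void with the remaining probability. Let $N_e$ be the number of draws equal to $e$.

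\begin{lem}\label{lem:repair}
Let $q$ be admissible, let $k\geq1/\eta$, and suppose that $\delta=k^2\rho\leq\eta^3$. There are $s^\star\in\R^E$ and $D\subseteq E$, both determined by the sample at accuracy $\rho$, such that:
\begin{enumerate}
\item $\|\cA(s^\star-\one)\|\leq(1+12\eta)\rho$.
\item $0\leq s^\star_e\leq2+N_e/p_e$ for all $e$, and $0\leq(1+\delta)s_e^\star-N_e/p_e\leq2\delta$ for all $e\notin D$.
\item $\Prob[e\in D]=O(\eta^{-1}\ce^{-\eta k/2})$ for every $e$.
\end{enumerate}
\end{lem}

The first two properties hold for every outcome, and no bound involves the dimension. The proof reveals the draws one at a time. It passes each draw through a linear filter that removes the few directions to which the two barriers are sensitive. What the filter removes is the repair.

\subsection{Finding the repair via SDP}

The filter is expensive, and we never compute it. Once $s^\star$ is known to exist, we can search for it with a semi-definite program. When $\rho$ is small, Lemma~\ref{lem:repair} confines $s^\star$ to a known box of side $\rho\cdot\poly(\eta^{-1}\log m)$. Across this box $\cA(s)$ varies by at most a factor $\poly(\eta^{-1}\log m)$ more than the accuracy we want, so a first-order method converges quickly. When $\rho$ is not small, we can afford powers of $1/\rho$.

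\begin{lem}\label{lem:round}
Let $q$ be admissible and $0<\rho\leq\eta^6$. With high probability, an algorithm $\Round(\{A_e\},q,\rho)$ returns $s\in\R^E_{\geq0}$ and $S\subseteq E$ such that
\[
|S|\leq T=\big\lceil\|q\|_1/\rho^2\big\rceil,\qquad\|\cA(s-\one)\|\leq(1+14\eta)\rho,\qquad\sum_{e\notin S}s_eq_e\leq5\eta^3\|q\|_1 .
\]
It makes $\poly(\eta^{-1}\log m)$ queries. If $T=O(m)$, the rest of the algorithm takes $m\cdot\poly(\eta^{-1}\log m)$ work and $\poly(\eta^{-1}\log m)$ depth.
\end{lem}

Algorithm~\ref{alg} calls $\Round$ once with the sharp rates, and then repeatedly on the weight left outside $S$. A call on an empty family is skipped.

\begin{algorithm}[h]
\caption{$\mathtt{Sparsify}(\{A_e\}_{e\in E},\eps,\eta)$}\label{alg}
\begin{algorithmic}[1]
\State Compute $t_e\in[\tr A_e,(1+\eta)\tr A_e]$ for all $e$ by Gaussian trace estimation;
\State For graphs, take $E_0$ and $q$ from Lemma~\ref{lem:graphrates}. For matrices, take $E_0=E$ and $q_e=4t_e$;
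\State $(s,S)\gets\Round(\{A_e\}_{e\in E_0},q,\rho_0)$, where $\rho_0=(1-20\eta)\eps$;
\State Set $s_e\gets1$ for $e\notin E_0$, and add these indices to $S$;
\For{$j=1,\dots,j_{\max}=\lceil\log_2(n/(\eta\eps))\rceil$}
\State $E_j\gets\{e\notin S:s_e>0\}$ and $\rho_j\gets2^{-j}\eta\eps$;
\State $(s',S')\gets\Round(\{s_eA_e/2\}_{e\in E_j},\{2s_et_e\}_{e\in E_j},\rho_j)$;
\State $s_e\gets s_es'_e$ for $e\in E_j$, and $S\gets S\cup S'$;
\EndFor
\State Set $s_e\gets0$ for $e\notin S$, and \textbf{return} $s$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorems~\ref{thm:graph} and~\ref{thm:matrix}]
Assume that all the high-probability events occur. In Line~2 we have $\|q\|_1\leq(\beta+O(\eta))n$, with $\beta=2$ for graphs and $\beta=4$ for matrices.

After Line~4, $\|\cA(s-\one)\|\leq(1+14\eta)\rho_0\leq(1-6\eta)\eps$. Iteration $j$ changes $\cA(s)$ by at most $2(1+14\eta)\rho_j\leq3\rho_j$ in norm. By induction, $\|\cA(s-\one)\|\leq(1-3\eta)\eps$ throughout the loop. In particular $\cA(s)\preceq2I$, so the matrices in Line~7 form a family. Their rates are admissible by Lemma~\ref{lem:tracerates}.

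Let $\tau_j=\sum_{e\notin S}s_e\tr A_e$ at the start of iteration $j$. Since $\tr A_e\leq3q_e$, Lemma~\ref{lem:round} gives $\tau_1\leq15\eta^3\|q\|_1=O(\eta^3n)$, and so $\tau_1\leq n$. The rates in iteration $j$ sum to at most $3\tau_j$, and hence
\[
\tau_{j+1}\leq\frac12\sum_{e\in E_j\setminus S'}s'_e\cdot2s_et_e\leq\frac{15}{2}\eta^3\tau_j\leq\frac{\tau_j}{8}.
\]
The part dropped in the last line thus has norm at most $8^{-j_{\max}}n\leq\eta\eps$, and the output solves Problem~\ref{prob}.

We now count $S$. Line~3 contributes $(\beta+O(\eta))n/\eps^2$ indices. Line~4 contributes at most $\lceil\eta^{-10}\rceil n=O(\eta n/\eps^2)$, because $\eps\leq\eta^6$. The loop contributes at most
\[
\sum_{j=1}^{j_{\max}}\Big(1+\frac{3\tau_j}{\rho_j^2}\Big)\leq j_{\max}+\frac{24\,\tau_1}{\eta^2\eps^2}\sum_{j\geq1}2^{-j}=O(\eta n/\eps^2).
\]
Finally, there are $O(\log m)$ calls to $\Round$, each with $T=O(n/\eps^2)=O(m)$. The bounds on work and depth follow from Lemmas~\ref{lem:normal}, \ref{lem:graphrates} and~\ref{lem:round}.
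\end{proof}

\subsection{Further discussion}

Earlier fast algorithms run many phases, and each phase spends a constant multiple of its natural error. Here all but an $O(\eta)$ fraction of the edges come from a single independent sample, which is why the constant is visible. Earlier discrepancy-based algorithms also move weights by a constant factor while controlling an error of order $\eps$, and pay a power of $1/\eps$ for this. For small $\eps$, our optimisation moves weights by only $\eps\cdot\poly(\eta^{-1}\log m)$.

The size bound is sharp as $\eps\to0$. We do not prove the exact Ramanujan bound $\eps=2\sqrt{d-1}/d$ for a fixed average degree $d$, and we have not optimised the exponent $1/6$ or the constant $\eta_0$. For constant $\eps$, the algorithm of~\cite{Vau} has fewer logarithmic factors than ours.

\section{Detailed analysis}\label{sec:details}

\subsection{Analysis of the sampling rates}

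\begin{proof}[Proof of Lemma~\ref{lem:tracerates}]
Take $R_0=2I$, $\Sigma=\frac{1+\eta}{2}I$, $\Gamma=0$ and $\cQ_e=\{2A_e/q_e,\ A_e/(2q_e)\}$. The first two conditions are immediate. For the third, note that $A_eRA_e\preceq(R\bullet A_e)A_e$, and that $R\bullet A_e\leq(1+\eta)q_e/2$ for $e\in E'$. By \eqref{eq:cov}, every vector $h$ satisfies
\[
\E\|\cB(g)h\|_R^2\leq\sum_{e\in E'}\frac{h^\rot A_eRA_eh}{q_e}\leq\frac{1+\eta}{2}\|h\|^2 .\qedhere
\]
\end{proof}

We turn to graphs. Let $\phi_u=J^\rot\one_u$, so that $A_e=w_e(\phi_u-\phi_v)(\phi_u-\phi_v)^\rot$ for $e=uv$. Put $K=\lceil\eta^{-10}\rceil$. Each vertex \emph{marks} its $K$ heaviest edges, or all its edges if it has fewer. Let $E_0$ be the set of edges marked by neither endpoint, and let $U$ be the set of their endpoints. For $u\in U$, let $d_u$ be the weighted degree of $u$ in $E_0$, and let $\theta_u$ be the smallest weight among the $K$ edges it marked. Every edge of $E_0$ at $u$ has weight at most $\theta_u$.

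\begin{lem}\label{lem:z}
In $\tO(m)$ work and $\tO(1)$ depth one can find $z\in\R^U_{>0}$ such that
\[
\sum_{u\in U}d_uz_u\leq2(1+\eta)n\qquad\text{and}\qquad\sum_{v:\,uv\in E_0}w_{uv}\frac{z_u}{z_u+z_v}\geq\frac1{z_u}\quad\text{for all }u\in U.
\]
\end{lem}

\begin{proof}
All sums over $v$ range over the neighbours of $u$ in $E_0$. Start from $z^{(0)}=0$, and let $z^{(i+1)}_u=(4+\sum_vw_{uv}z^{(i)}_v)/(3d_u)$. By induction the sequence is non-decreasing, and $\sum_ud_u(z_u^{(i+1)}-z_u^{(i)})=4|U|/3^{i+1}$. Hence $\sum_ud_uz_u^{(i)}\leq2n$, and
\[
\sum_vw_{uv}\big(3z^{(i)}_u-z^{(i)}_v\big)=4-3d_u\big(z_u^{(i+1)}-z_u^{(i)}\big)\geq4(1-n/3^{i}).
\]
Take $i=\lceil\log_3(2n/\eta)\rceil$ and $z=(1+\eta)z^{(i)}$, so that $\sum_vw_{uv}(3z_u-z_v)\geq4$. It remains to use $z_u^2/(z_u+z_v)\geq(3z_u-z_v)/4$, which is a rearrangement of $(z_u-z_v)^2\geq0$.
\end{proof}

We use $z$ to split the graph into stars. For $u\in U$ define
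\[
c_{uv}=\begin{cases}w_{uv}\big(\frac{z_u}{z_u+z_v}+\eta\big)&\text{if }uv\in E_0,\\ \theta_u/2&\text{if $u$ marked $uv$},\\0&\text{otherwise},\end{cases}
\qquad c_u=\sum_vc_{uv},\qquad\pi_{uv}=\frac{c_{uv}}{c_u},
\]
and put $c_{uv}=0$ for $u\notin U$. Then $c_{uv}+c_{vu}\leq(1+2\eta)w_{uv}$ on every edge. Lemma~\ref{lem:z} and the bounds $c_{uv}\leq2\theta_u$ and $c_u\geq K\theta_u/2$ give
\begin{equation}\label{eq:star}
c_u\geq1/z_u,\qquad c_u\geq\eta d_u,\qquad\pi_{uv}\leq4/K .
\end{equation}
For $u\in U$ and $e=uv\in E_0$ define
\[
\bar\phi_u=\sum_v\pi_{uv}\phi_v,\qquad a_u=\phi_u-\bar\phi_u,\qquad r_e=\bar\phi_u-\bar\phi_v,
\]
so that $\phi_u-\phi_v=a_u-a_v+r_e$. Finally let
\[
P=\sum_{u\in U}c_ua_ua_u^\rot,\qquad P'=\sum_{u\in U}\sum_vc_{uv}(\phi_v-\bar\phi_u)(\phi_v-\bar\phi_u)^\rot .
\]
Splitting the second moment of each star into its mean and its variance gives
\begin{equation}\label{eq:PP}
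P+P'=\sum_{u\in U}\sum_vc_{uv}(\phi_u-\phi_v)(\phi_u-\phi_v)^\rot\preceq(1+2\eta)\sum_{e\in E}A_e\preceq(1+2\eta)I .
\end{equation}
In particular $\tr(P+P')\leq(1+2\eta)n$. Because each $\bar\phi_u$ averages many vertices, the remainders $r_e$ are small in total.

\begin{lem}\label{lem:rem}
$\sum_{e\in E_0}w_e\|r_e\|^2\leq102\,\eta^4n$.
\end{lem}

\begin{proof}
From $r_e=(\phi_u-\phi_v)-a_u+a_v$, \eqref{eq:star} and \eqref{eq:PP} we obtain
\begin{equation}\label{eq:rop}
\sum_{e\in E_0}w_er_er_e^\rot\preceq3I+3\sum_{u\in U}d_ua_ua_u^\rot\preceq3I+\frac3\eta P\preceq\frac4\eta I .
\end{equation}
We show that the $r_e$ nearly lie in a subspace of small dimension. Let $\gamma=K^{-1/2}\leq\eta^5$, and let $V_1$ contain each vertex independently with probability $\gamma$. For $u\in U$ put
\[
\mu_u=\frac1\gamma\sum_{v\in V_1}\pi_{uv},\qquad y_u=\frac1\gamma\sum_{v\in V_1}\pi_{uv}(\phi_v-\bar\phi_u).
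\]
Then $\E\mu_u=1$ and $\E y_u=0$. Since $\pi_{uv}/\gamma\leq4\gamma$, we also have
\[
\operatorname{Var}\mu_u\leq4\gamma,\qquad\E\|y_u\|^2\leq4\gamma\sum_v\pi_{uv}\|\phi_v-\bar\phi_u\|^2 .
\]
By Chebyshev's inequality, $\Prob[\mu_u<1/2]\leq16\gamma$. Let $\Pi$ be the orthogonal projection onto the span of the vectors $\phi_v$ with $v\in V_1$ and the vectors $\phi_u$ with $\mu_u<1/2$. Its expected rank is at most $17\gamma n$.

If $\mu_u\geq1/2$, then $(I-\Pi)y_u=-\mu_u(I-\Pi)\bar\phi_u$, so $\|(I-\Pi)\bar\phi_u\|\leq2\|y_u\|$. Otherwise $\|(I-\Pi)\bar\phi_u\|=\|(I-\Pi)a_u\|\leq\|a_u\|$. Using $d_u\leq c_u/\eta$, we get
\[
\E\sum_{u\in U}d_u\|(I-\Pi)\bar\phi_u\|^2\leq\frac{16\gamma}{\eta}\tr(P+P')\leq\frac{17\gamma n}{\eta}.
\]
Now split $r_e$ into $\Pi r_e$ and $(I-\Pi)r_e$, and apply \eqref{eq:rop} to the first part:
\[
\sum_{e\in E_0}w_e\|r_e\|^2\leq\frac4\eta\,\E[\operatorname{rank}\Pi]+2\,\E\sum_{u\in U}d_u\|(I-\Pi)\bar\phi_u\|^2\leq\frac{102\,\gamma n}{\eta}.\qedhere
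\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graphrates}]
For a vector $h$, write $f=Jh$, so that $f_u=\langle h,\phi_u\rangle$, and let $\bar f_u=\sum_v\pi_{uv}f_v=\langle h,\bar\phi_u\rangle$. One product with $J$ yields $\langle h,r_e\rangle=\bar f_u-\bar f_v$ for all $e=uv\in E_0$. So $O(\log m)$ Gaussian vectors give estimates $\tilde r_e\in[\|r_e\|^2,2\|r_e\|^2]$. We set
\[
q_e=w_e(z_u+z_v)+\eta^{-3}w_e\tilde r_e\qquad(e=uv\in E_0).
\]
By Lemmas~\ref{lem:z} and~\ref{lem:rem}, $\|q\|_1\leq2(1+\eta)n+204\,\eta n$. To prove admissibility, take
\[
R_0=(P+\eta I)^{-1},\qquad\Sigma=P'+7\eta I,\qquad(\Gamma g)_u=z_u\sum_{e\in E_0:\,e\ni u}\frac{w_eg_e}{\sqrt{q_e}}\quad(u\in U).
\]
The first condition follows from \eqref{eq:PP}.

\emph{The second condition.} We have $\|\Gamma_e\|^2=w_e^2(z_u^2+z_v^2)/q_e\leq q_e$. Let $C$ be the matrix with columns $\sqrt{c_u}\,a_u$. Then $P=CC^\rot$, so $C^\rot R_0C\preceq I$. With \eqref{eq:star}, this gives for all real $\alpha,\alpha'$ and $e=uv\in E_0$
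\begin{equation}\label{eq:R0}
\|\alpha a_u+\alpha'a_v\|_{R_0}^2\leq\alpha^2z_u+\alpha'^2z_v,\qquad\|r_e\|_{R_0}^2\leq\|r_e\|^2/\eta .
\end{equation}
Hence $R_0\bullet A_e\leq2w_e(z_u+z_v)+2w_e\|r_e\|^2/\eta\leq2q_e$. Let $N=\lfloor1/(2\eta)\rfloor$. The set $\cQ_e$ consists of $A_e/(2q_e)$, the matrix $\eta\,r_er_e^\rot/\|r_e\|^2$ if $r_e\neq0$, and the $N$ matrices $y_iy_i^\rot$ with
\[
y_i=\cos\Big(\frac{i\pi}{N}\Big)\frac{a_u}{\sqrt{z_u}}+\sin\Big(\frac{i\pi}{N}\Big)\frac{a_v}{\sqrt{z_v}},\qquad0\leq i<N .
\]
By \eqref{eq:R0}, each of them satisfies $R_0\bullet Q\leq1$.

\emph{The third condition.} Let $R$, $E'$ and $g$ be as in Definition~\ref{def:adm}, and let $e=uv\in E'$. Consider the $2\times2$ Gram matrix of $a_u/\sqrt{z_u}$ and $a_v/\sqrt{z_v}$ with respect to $R$. Up to sign, its top eigenvector is within angle $\pi/(2N)$ of a tested direction. Its norm is therefore at most $(1+\eta)/\cos^2(\pi/(2N))\leq1+2\eta$. Thus
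\begin{equation}\label{eq:R}
\|\alpha a_u+\alpha'a_v\|_{R}^2\leq(1+2\eta)(\alpha^2z_u+\alpha'^2z_v),\qquad\|r_e\|_{R}^2\leq(1+\eta)\|r_e\|^2/\eta .
\end{equation}
Fix a unit vector $h$, with $f$ and $\bar f$ as above. Then
\[
\cB(g)h=\sum_{e=uv}\frac{w_eg_e}{\sqrt{q_e}}(f_u-f_v)(a_u-a_v+r_e)=b_1+b_2+b_3,
\]
where
\begin{gather*}
b_1=\sum_{e=uv}\frac{w_eg_e}{\sqrt{q_e}}\big[(\bar f_u-f_v)a_u+(\bar f_v-f_u)a_v\big],\\
b_2=\sum_{e=uv}\frac{w_eg_e}{\sqrt{q_e}}(f_u-f_v)r_e,\qquad
b_3=\sum_{u\in U}(\Gamma g)_u\,\frac{f_u-\bar f_u}{z_u}\,a_u .
\end{gather*}
We bound each term with \eqref{eq:cov} and \eqref{eq:R}. Since $w_e^2z_u/q_e\leq w_ez_u/(z_u+z_v)\leq c_{uv}$,
\[
\E\|b_1\|_R^2\leq(1+2\eta)\sum_{e=uv\in E'}\big[c_{uv}(\bar f_u-f_v)^2+c_{vu}(\bar f_v-f_u)^2\big]\leq(1+2\eta)\,h^\rot P'h .
\]
Since $q_e\geq\eta^{-3}w_e\|r_e\|^2$,
\[
\E\|b_2\|_R^2\leq(1+\eta)\eta^2\sum_{e=uv\in E'}w_e(f_u-f_v)^2\leq(1+\eta)\eta^2 .
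\]
The vector $\Gamma g/\eta$ has second moment at most $I$, and is supported on the endpoints of $E'$. Hence
\[
\E\|b_3\|_R^2\leq(1+2\eta)\eta^2\sum_{u\in U}\frac{(f_u-\bar f_u)^2}{z_u}\leq(1+2\eta)\eta^2\,h^\rot Ph\leq(1+2\eta)^2\eta^2 .
\]
By the triangle inequality and $h^\rot P'h\leq1+2\eta$,
\[
\E\|\cB(g)h\|_R^2\leq\Big(\sqrt{(1+2\eta)\,h^\rot P'h}+2.1\eta\Big)^2\leq h^\rot P'h+7\eta=h^\rot\Sigma h .\qedhere
\]
\end{proof}

\subsection{Existence proof for the repair}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
The hypotheses give $k\rho\leq\eta^4$ and $\rho\leq\eta^5$. Put $\zeta=7\rho$.

\emph{The process.} We maintain vectors $x_t,y_t\in\R^E$ and two positive definite matrices $R_t^+,R_t^-$, starting from $x_0=y_0=0$ and $R_0^\pm=R_0$. An index $e$ \emph{dies} at the first time $t$ at which $|y_{t,e}|>\delta/2$, or $R_t^\pm\bullet Q>1+\eta$ for some sign and some $Q\in\cQ_e$. Let $E'$ be the set of indices alive at time $t<T$, and let $\E_t$ denote expectation given $j_1,\dots,j_t$. On $\R^{E'}$ define $H\succeq0$ and the filter $F$ by
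\[
g^\rot Hg=\sum_{\pm}\big\|(R_t^\pm)^{1/2}\,\cB(g)\,(R_t^\pm)^{1/2}\big\|_F^2+\|\Gamma g\|^2,\qquad F=(I+k^2H)^{-1}.
\]
The next draw defines
\[
\xi_e=\frac{\one[j_{t+1}=e]-p_e/T}{\sqrt{p_e}}\quad(e\in E'),\qquad g=F\xi,\qquad\Delta=\cB(g).
\]
We extend $\xi$ and $g$ by zero outside $E'$, and update
\begin{gather*}
x_{t+1,e}=x_{t,e}+\frac{g_e}{\sqrt{p_e}},\qquad y_{t+1,e}=y_{t,e}+\frac{\xi_e-g_e}{\sqrt{p_e}},\\
(R_{t+1}^\pm)^{-1}=(R_t^\pm)^{-1}\mp\Delta+(1+\eta)\,\E_t[\Delta R_t^\pm\Delta].
\end{gather*}
Note that $\Delta=\cA(x_{t+1}-x_t)/\rho$. Let $D$ be the set of indices that die by time $T$, and let $s^\star=\one+x_T/(1+\delta)$.

\emph{The steps are small.} We have $\E_t\xi=0$ and $\E_t[\xi\xi^\rot]\preceq I/T$. As $F$ is a function of $H$,
\begin{equation}\label{eq:F}
0\preceq F\preceq I,\qquad FHF\preceq\frac{I}{4k^2},\qquad(I-F)^2\preceq I-F\preceq k^2H .
\end{equation}
A living index has $R_t^\pm\bullet A_e\leq2(1+\eta)q_e$. Therefore
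\begin{equation}\label{eq:H}
H_{ee}\leq\sum_\pm\frac{(R_t^\pm\bullet A_e)^2}{q_e}+q_e\leq10\rho^2p_e,\qquad\|g\|_H\leq\|\xi\|_H\leq\sum_{e\in E'}|\xi_e|\sqrt{H_{ee}}\leq2\sqrt{10}\,\rho\leq\zeta .
\end{equation}
Fix a sign, write $R=R_t^\pm$, and put
\[
X=\pm R^{1/2}\Delta R^{1/2},\qquad\Lambda=\E_t[X^2],\qquad Y=X-(1+\eta)\Lambda .
\]
By \eqref{eq:H}, $\|X\|\leq\zeta$, $\|\Lambda\|\leq\zeta^2$ and $\|Y\|\leq2\zeta<1/2$. So $R_{t+1}^\pm=R^{1/2}(I-Y)^{-1}R^{1/2}$ is again positive definite, and the process is well defined.

\emph{The first property.} By \eqref{eq:F}, the vector $\sqrt T\,g$ has second moment at most $I$. The second moment of $\sqrt T\,\Gamma g$ has norm at most $\|FHF\|\leq\eta^2$. Admissibility therefore gives $\E_t[\Delta R_t^\pm\Delta]\preceq\Sigma/T$. Summing the updates and using $(R_T^\pm)^{-1}\succ0$, we get
\[
\pm\cA(x_T)/\rho\preceq R_0^{-1}+(1+\eta)\Sigma\preceq(1+12\eta)I .
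\]
This proves the first property, since $s^\star-\one=x_T/(1+\delta)$.

\emph{The second property.} By the Cauchy--Schwarz inequality for the form $I-F$, together with \eqref{eq:F} and \eqref{eq:H}, a living index satisfies
\begin{equation}\label{eq:yinc}
\begin{aligned}
|y_{t+1,e}-y_{t,e}|&\leq\frac{k^2\sqrt{H_{ee}}\,\|\xi\|_H}{\sqrt{p_e}}\leq23\rho\delta,\\
\E_t\big[(y_{t+1,e}-y_{t,e})^2\big]&\leq\frac{k^2H_{ee}}{Tp_e}\leq\frac{10k^2\rho^2}{T}.
\end{aligned}
\end{equation}
The coordinates of a dead index never change, so $|y_{T,e}|\leq\delta/2+23\rho\delta\leq\delta$ for every $e$. If $e$ takes part in exactly the first $\sigma$ steps, then
\[
x_{T,e}=\sum_{t=1}^{\sigma}\Big(\frac{\one[j_t=e]}{p_e}-\frac1T\Big)-y_{T,e}.
\]
Hence $-1-\delta\leq x_{T,e}\leq N_e/p_e+\delta$, which gives $0\leq s_e^\star\leq2+N_e/p_e$. If $e\notin D$, then $\sigma=T$ and $(1+\delta)s^\star_e-N_e/p_e=\delta-y_{T,e}\in[0,2\delta]$.

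\emph{The third property.} We use $\ce^a\leq1+a+a^2$ for $|a|\leq1$. The sequence $y_{t,e}$ is a martingale. By \eqref{eq:yinc} and $k/\delta=1/(k\rho)$, both sequences $\exp(\pm ky_{t,e}/\delta)\,(1+10/T)^{-t}$ are supermartingales. Ville's inequality gives
\begin{equation}\label{eq:ytail}
\Prob\Big[\max_t|y_{t,e}|>\delta/2\Big]\leq2\,\ce^{10-k/2}.
\end{equation}

Next fix a sign and a non-zero test $Q$, and let $\varphi_t=R_t^\pm\bullet Q$. With $R,X,\Lambda,Y$ as above, the matrix $\bar Q=R^{1/2}QR^{1/2}/\varphi_t$ is \textsf{PSD} with trace one. Since $(I-Y)^{-1}=I+Y+Y(I-Y)^{-1}Y$, we have $\varphi_{t+1}/\varphi_t=1+\psi$, where
\[
\psi=\bar Q\bullet X-(1+\eta)\nu+b,\qquad\nu=\bar Q\bullet\Lambda\in[0,\zeta^2],\qquad b=\bar Q\bullet\big(Y(I-Y)^{-1}Y\big)\in[0,8\zeta^2].
\]
As $\E_tX=0$, we have $\E_t[Y^2]=\Lambda+(1+\eta)^2\Lambda^2\preceq(1+2\zeta^2)\Lambda$. Therefore
\[
\E_tb\leq\frac{1+2\zeta^2}{1-2\zeta}\,\nu\leq(1+\eta/2)\nu,\qquad\text{and so}\qquad\E_t\psi\leq-\eta\nu/2 .
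\]
The filter controls the first-order term. Write $\bar Q\bullet X=v^\rot g$, where $v\in\R^{E'}$ is the vector with entries $\pm\bar Q\bullet(R^{1/2}A_eR^{1/2})/\sqrt{q_e}$. Since $\|\bar Q\|_F\leq1$, every $g'\in\R^{E'}$ satisfies $(v^\rot g')^2\leq g'^\rot Hg'$. That is, $vv^\rot\preceq H$. Hence
\[
\E_t\big[(\bar Q\bullet X)^2\big]\leq\frac{\|Fv\|^2}{T}\leq\frac{\|FHF\|}{T}\leq\frac1{4k^2T},
\]
and
\[
\E_t[\psi^2]\leq3\Big(\frac1{4k^2T}+4\zeta^2\nu+16\zeta^2\nu\Big)\leq\frac1{k^2T}+60\zeta^2\nu .
\]
Moreover $k|\psi|\leq2k\zeta\leq1$ and $60k\zeta^2\leq\eta/2$. It follows that
\[
\E_t\big[(1+\psi)^k\big]\leq\E_t\big[\ce^{k\psi}\big]\leq1+\frac1T-k\nu\Big(\frac\eta2-60k\zeta^2\Big)\leq1+\frac1T .
\]
So $\varphi_t^k\,(1+1/T)^{-t}$ is a supermartingale, and $\varphi_0\leq1$. By Ville's inequality,
\[
\Prob\Big[\max_t\varphi_t>1+\eta\Big]\leq\ce\,(1+\eta)^{-k}\leq3\,\ce^{-\eta k/2}.
\]
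A union bound over both signs, the at most $1/\eta$ tests of $e$, and \eqref{eq:ytail} completes the proof.
\end{proof}

\subsection{Solving the SDP in nearly-linear time}

We use the Frank--Wolfe method~\cite{FW} on a soft maximum of eigenvalues, with gradients estimated by random projections as in~\cite{AK,SS}. Given $\rho>0$ and $c\in\R^E_{\geq0}$, define
\[
\Phi(s)=\max\big\{\|\cA(s-\one)\|/\rho,\ c^\rot s\big\}.
\]

\begin{lem}\label{lem:fw}
Let $\cK=\prod_e[\ell_e,u_e]$, and let $\chi\geq1$ be an upper bound on $\|\cA(u-\ell)\|/\rho$ and on $c^\rot(u-\ell)$. Suppose that some $s^\star\in\cK$ has $\Phi(s^\star)\leq2$. Then with high probability one can find $s\in\cK$ with $\Phi(s)\leq\Phi(s^\star)+\eta$, using $\poly(\chi\eta^{-1}\log m)$ queries and coordinate-wise operations or sums on vectors of length at most $m$.
\end{lem}

\begin{proof}
Let $X(s)=\cA(s-\one)/\rho$ and $\cC(s)=X(s)\oplus(-X(s))\oplus(c^\rot s)$, so that $\Phi(s)=\lambda_{\max}(\cC(s))$. Put
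\[
\lambda=\frac{10\ln(3m)}{\eta},\qquad\Psi(s)=\frac1\lambda\ln\tr\ce^{\lambda\cC(s)},\qquad\alpha=\frac{\eta}{10\chi},\qquad\theta=\frac{\eta}{10\lambda\chi^2}.
\]
The function $\Psi$ is convex, and $\Phi\leq\Psi\leq\Phi+\eta/10$. As the $A_e$ are \textsf{PSD}, any $s,v\in\cK$ satisfy $\|\cC(v)-\cC(s)\|\leq\chi$. The Golden--Thompson inequality and $\ce^a\leq1+a+a^2$ then give
\begin{equation}\label{eq:smooth}
\Psi(s+\theta(v-s))\leq\Psi(s)+\theta\,\nabla\Psi(s)^\rot(v-s)+\lambda\theta^2\chi^2 .
\end{equation}
Write $\ce^{\lambda\cC(s)}/\tr\ce^{\lambda\cC(s)}=Y_+\oplus Y_-\oplus Y_0$. Then
\[
\partial_e\Psi(s)=Y_+\bullet A_e/\rho-Y_-\bullet A_e/\rho+Y_0c_e .
\]
Suppose that each of these three terms is known up to a factor $1\pm\alpha$. Let $v_e=\ell_e$ if the resulting estimate of $\partial_e\Psi(s)$ is positive, and $v_e=u_e$ otherwise. Then $v$ minimises the estimated linear function over $\cK$, so
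\[
\nabla\Psi(s)^\rot(v-s^\star)\leq\alpha\Big[(Y_++Y_-)\bullet\cA(u-\ell)/\rho+Y_0\,c^\rot(u-\ell)\Big]\leq\alpha\chi .
\]
We replace $s$ by $s+\theta(v-s)$. By \eqref{eq:smooth} and convexity, the gap $\Psi(s)-\Psi(s^\star)$ becomes at most $(1-\theta)$ times its old value plus $\theta\eta/5$. Starting from $s=\ell$, the gap is at most $\chi$. After $\lceil\theta^{-1}\ln(10\chi/\eta)\rceil$ steps it is at most $3\eta/10$, which proves the bound on $\Phi(s)$.

It remains to compute the estimates. Only signs matter, so the common normalisation can be ignored, and it suffices to estimate $\ce^{\pm\lambda X}\bullet A_e$ for $X=X(s)$. On $\cK$ we have $\|X\|\leq\chi+2$. The Taylor polynomial $p$ of the exponential of degree $O(\lambda\chi+\ln(1/\alpha))$ has relative error at most $\alpha/10$ on the interval $|a|\leq\lambda(\chi+2)/2$. So the matrix $P_\pm=p(\pm\lambda X/2)$ satisfies
\[
(1-\alpha/4)\,\ce^{\pm\lambda X}\preceq P_\pm^2\preceq(1+\alpha/4)\,\ce^{\pm\lambda X}.
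\]
Averaging $(P_\pm h)^\rot A_e(P_\pm h)$ over $O(\alpha^{-2}\log m)$ fresh Gaussian vectors $h$ estimates $P_\pm^2\bullet A_e$ within $1\pm\alpha/4$, for all $e$ at once. Each vector $h$ costs $\deg p+1$ queries for each sign.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We describe one trial. Draw a sample at accuracy $\rho$, and let $S=\{e:N_e>0\}$, so that $|S|\leq T$. This takes $\tO(m)$ work and $\tO(1)$ depth by prefix sums and sorting. Let $c_e=q_e/(4\eta^3\|q\|_1)$ for $e\notin S$, and $c_e=0$ for $e\in S$. We choose $k$ and the box $\cK$ according to the size of $\rho$, and take $s^\star$, $D$ and $\delta$ from Lemma~\ref{lem:repair}.

\emph{Case 1: $\rho\leq\eta^5/(10\ln m)^2$.} Let $k=10\eta^{-1}\ln m$, so that $\delta\leq\eta^3$, and let
\[
\ell_e=\frac{N_e/p_e}{1+\delta},\qquad u_e=\frac{N_e/p_e+2\delta}{1+\delta},\qquad\chi=2k^2 .
\]
Then $\|\cA(u-\ell)\|/\rho\leq2\delta/\rho=\chi$ and $c^\rot(u-\ell)\leq1/2$. Since $1/\eta\leq m$, we have $\Prob[D\neq\emptyset]=O(m^{-3})\leq1/10$. If $D=\emptyset$, then $s^\star\in\cK$ and $c^\rot s^\star\leq1/2$.

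\emph{Case 2: $\rho>\eta^5/(10\ln m)^2$.} Let $k=\eta^{-3/2}$, so that again $\delta\leq\eta^3$, and let
\[
\ell_e=0,\qquad u_e=2+N_e/p_e,\qquad\chi=(\ln m+7)/\rho=\poly(\eta^{-1}\log m).
\]
Here $s^\star\in\cK$ always, and $c^\rot(u-\ell)\leq\eta^{-3}\leq\chi$. Since $\|A_e\|/p_e\leq3\rho^2\leq1$, the matrix Chernoff bound gives $\|\sum_eN_eA_e/p_e\|\leq\ln m+5$ with probability at least $9/10$. In that event $\|\cA(u-\ell)\|/\rho\leq\chi$. For small enough $\eta_0$ we have $\Prob[e\in D]\leq\eta^3/10$. By Markov's inequality, $\sum_{e\in D}q_e\leq\eta^3\|q\|_1$ with probability at least $9/10$. For $e\notin S$ we have $s_e^\star\leq2\delta$ if $e\notin D$, and $s_e^\star\leq2$ if $e\in D$. So in that event $c^\rot s^\star\leq(2\delta+2\eta^3)/(4\eta^3)\leq1$.

In both cases, with probability at least $4/5$ the hypotheses of Lemma~\ref{lem:fw} hold with $\Phi(s^\star)\leq1+12\eta$. We run its algorithm for the prescribed number of steps. It always returns some $s\in\cK$, and with probability at least $3/4$ this $s$ has $\Phi(s)\leq1+13\eta$.

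We check the result with the power method. For $X=\cA(s-\one)/\rho$ and a Gaussian vector $h$, with high probability $\|X^ih\|$ is within a factor $m^{O(1)}$ of $\|X\|^i$. Taking $i=O(\eta^{-1}\log m)$ thus gives an estimate in $[\Phi(s),(1+\eta/2)\Phi(s)]$. We accept the trial if this estimate is at most $1+14\eta$. With high probability, one of $O(\log m)$ independent trials is accepted, and every accepted trial has $\Phi(s)\leq1+14\eta$. This is the required norm bound, and it also gives $\sum_{e\notin S}s_eq_e\leq4(1+14\eta)\eta^3\|q\|_1\leq5\eta^3\|q\|_1$.
\end{proof}

\subsection{Normalising the input}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
For graphs take $J=\Upsilon B^\rot W^{1/2}$, with $\Upsilon$ from Theorem~\ref{thm:solver}. Then $JJ^\rot=\Upsilon L_G\Upsilon$ lies between $(1-\eta/2)^2L_G^\dagger$ and $L_G^\dagger$.

For matrices, scale so that $\tr M=1$, and run the Newton--Schulz iteration $J_0=I$, $J_{i+1}=J_i(3I-MJ_i^2)/2$. On an eigenvector of $M$ with eigenvalue $\mu>0$, write the eigenvalue of $J_i$ as $t_i/\sqrt\mu$. Then $t_0=\sqrt\mu$ and $t_{i+1}=t_i(3-t_i^2)/2\in(0,1]$. While $t_i\leq1/2$ it grows by a factor of at least $11/8$, and afterwards $1-t_{i+1}\leq\frac58(1-t_i)$. After $O(\log(n\kappa/\eta))$ iterations we have $t_i^6\geq1-\eta$, and $J=MJ_i^3$ satisfies the required bounds.

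In both settings a query needs $O(1)$ products with $J$ or $J^\rot$ and one pass over the non-zero entries of the $M_e$. The matrix $\sum_eA_e=J^\rot MJ$ has the same non-zero eigenvalues as $M^{1/2}JJ^\rot M^{1/2}\preceq I$. So it is at most $I$ and has trace at most $n$.

Finally, let $f$ lie in the range of $M$, which is also the range of $J$, and put $h=J^\rot(JJ^\rot)^\dagger f$. Then $Jh=f$ and $\|h\|^2=f^\rot(JJ^\rot)^\dagger f\leq f^\rot Mf/(1-\eta)$. If $\|\cA(s-\one)\|\leq(1-\eta)\eps$, then
\[
\Big|f^\rot\Big(\sum_es_eM_e-M\Big)f\Big|=\big|h^\rot\cA(s-\one)h\big|\leq\eps\,f^\rot Mf .
\]
Every $M_e$ vanishes on the kernel of $M$, so this holds for all $f\in\R^n$.
\end{proof}

\end{document}
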